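\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\bT}{\mathbf T}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Solve}{\textsc{Solve}}

\title{Restarted Halpern Anchoring with Probes:\\ Subpolynomial Dependence on Conditioning in Nearly Linear Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a method that stores only a few vectors can find a fixed point of a nonexpansive operator on $\R^d$. Restarted Halpern iteration needs $O(\alpha^{-1}\log(1/\epsilon))$ evaluations, where $\alpha$ is the sharpness constant. Cutting-plane methods avoid the factor $\alpha^{-1}$, but they store $d^2$ numbers. We show that a fixed power of $\alpha^{-1}$ is not the price of small memory. For every fixed $\delta>0$, we give a randomized method that uses $\widetilde O(d)$ bits and $\widetilde O(d^{C}\alpha^{-\delta})$ evaluations, where $C$ does not depend on $\delta$. Without sharpness, it reaches fixed point residual $\epsilon$ in $\widetilde O(d^C\epsilon^{-\delta})$ evaluations. We assume that the Jacobian of the operator is Lipschitz, but only the logarithm of its Lipschitz constant enters the bounds. The method represents a dense preconditioner by a few points, called probes, and rereads its entries from the operator when they are needed. The bounds extend to smooth convex minimization, smooth saddle point problems, PDHG, and linear programs with exponentially many constraints given by a softmax oracle.
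\end{abstract}

\section{Introduction}
Algorithms for linear programming (LP), and for convex optimization in general, fall into two groups. Interior-point and cutting-plane methods depend only logarithmically on accuracy and conditioning, but they keep a factorization or an ellipsoid, which can take $d^2$ numbers in dimension $d$. First-order methods keep a few vectors. This is a main reason for their success on very large LPs \cite{PDLP}, and they pay for it with a polynomial dependence on conditioning.

The restarted Halpern PDHG of Lu and Yang \cite{LY} shows this dependence clearly. One step of the primal-dual hybrid gradient method (PDHG) is a nonexpansive operator $T$. Halpern iteration pulls each step toward an anchor and reaches $\|x-T(x)\|\le\epsilon$ in $O(1/\epsilon)$ steps. If $\alpha\,\dist(x,\Fix T)\le\|x-T(x)\|$, restarting the anchor gives distance $\epsilon$ in $O(\alpha^{-1}\log(1/\epsilon))$ steps. Both rates are optimal when the dimension is unrestricted \cite{AHLL,PR}.

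However, those lower bounds need a dimension of order at least $1/\epsilon$ or $1/\alpha$. The constant $\alpha$ can be smaller than any fixed power of $1/d$, because of Hoffman constants or near-degeneracy \cite{LY,CHTV}. In that regime, cutting planes are far faster, and the only argument for Halpern iteration is its memory. For the related feasibility problem this argument is conclusive: Blanchard \cite{B24} proved that nearly linear memory forces essentially the query complexity of gradient descent. This raises two questions:
\begin{itemize}
\item Must a fixed point method with nearly linear memory pay a fixed power of $1/\alpha$ or $1/\epsilon$?
\item Can one polynomial in $d$ bound the number of evaluations for every inverse-polynomial accuracy, with subquadratic memory?
\end{itemize}
For operators with a Lipschitz Jacobian, the answers are no and yes, even if the Lipschitz constant is very large. Our contributions are as follows.
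\begin{itemize}
\item We introduce a recursive restart scheme that preconditions itself by probing the operator (Section~\ref{sec:alg}).
\item We prove that it needs $\widetilde O(d)$ bits and $\widetilde O(d^C\epsilon^{-\delta})$ or $\widetilde O(d^C\alpha^{-\delta})$ evaluations for every fixed $\delta>0$. Letting $\delta$ decrease gives a subpolynomial dependence (Sections~\ref{sec:rate} and~\ref{sec:memory}).
\item We show that the Jacobians at one suitable pair of points reduce the distortion of a level set from $R$ to about $R^{3/4}$ (Section~\ref{sec:epoch}). This is why a few points can stand in for an ellipsoid.
\item We derive the same bounds for convex minimization, saddle point problems and LP (Section~\ref{sec:ext}).
\end{itemize}
These are complexity results. The exponent $C$ is large, and we make no claim about practical performance. We do not obtain a polylogarithmic dependence on $1/\alpha$, and we do not treat arbitrary nonsmooth black boxes.

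\subsection{Related literature}
{\bf First-order methods for LP.} Restarted PDHG was analyzed in \cite{AHLL} and its Halpern version in \cite{LY}. Later work refines the condition number, through active set identification \cite{DILY}, circuit imbalance \cite{CHTV} or level-set geometry \cite{XF}. Each of these bounds is polynomial in its condition number. We share with \cite{XF} the principle that a well-rounded level set makes a first-order method fast.

{\bf Halpern iteration.} Anchoring goes back to Browder \cite{Br} and Halpern \cite{Ha}. The sharp residual bound is due to Lieder \cite{Li}, and its exact optimality in high dimension to Park and Ryu \cite{PR}.

{\bf Cutting planes and higher-order methods.} Ellipsoid methods find fixed points with $\mathrm{poly}(d)\log(1/\epsilon)$ evaluations and quadratic memory \cite{STW,HKS}. Methods that use a Lipschitz Jacobian or Hessian, such as \cite{MS}, lower the exponent of $1/\epsilon$ to a smaller constant, and they depend polynomially on that Lipschitz constant.

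{\bf Memory and queries.} Woodworth and Srebro \cite{WS} asked for the trade-off between memory and subgradient queries in nonsmooth convex minimization. Subquadratic memory forces a number of queries that is superlinear in $d$ \cite{MSSV,BZJ1,CP}. The closest upper bound that we know is recursive cutting planes \cite{BZJ2}, with $O((d^2/p)\log(1/\epsilon))$ bits and $(O((d/p)\log(1/\epsilon)))^p$ queries for a parameter $p\le d$. With polynomially many queries, this saves only a constant factor of memory. To our knowledge, no earlier method answers the second question above, even for smooth convex functions. Our results show that the lower bound of \cite{B24} does not extend to smooth problems. They do not settle the nonsmooth question of \cite{WS}.

{\bf Tools.} We view monotone operators as positive sets of an indefinite form, following Minty \cite{Mi} and Fitzpatrick \cite{Fi}. We also use barycentric spanners \cite{AK}, the linearization of formulas \cite{Va}, and determinants computed from traces \cite{Cs}. Linear systems are known to be solvable in nearly linear space \cite{LNY}; we include a short proof of the version that we need.

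\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|u\|_M=\ip{u}{Mu}^{1/2}$. Constants hidden in $O(\cdot)$ are absolute. The notation $\widetilde O$ hides constants and polylogarithmic factors that may depend on $\delta$. Throughout, $T$ satisfies the following.
\begin{ass}\label{ass}
The map $T:\R^d\to\R^d$ is nonexpansive and differentiable, and $\|DT(x)-DT(x')\|\le H\|x-x'\|$ for a known $H\ge1$.
\end{ass}
Algorithms use fixed-point numbers with $\beta$ bits on each side of the binary point, where $\beta$ will be polylogarithmic. An \emph{evaluation} returns a vector within $2^{-\beta}$ of $T(x)$, and the same vector whenever $x$ is repeated. No derivative oracle is used. \emph{Memory} counts every bit of working storage outside the oracle.

\section{Restarted anchoring with probes}\label{sec:alg}
This section presents the method. For an anchor $a$ and $\gamma\in(0,1/2]$, let $x_\gamma(a)$ be the unique solution of the \emph{anchored equation}
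\begin{equation}\label{eq:anchored}
x=\gamma a+(1-\gamma)T(x)\ .
\end{equation}
An epoch of Halpern iteration of length $1/\gamma$ plays the role of one such solve. We will solve \eqref{eq:anchored} by a recursion on $\gamma$.

{\bf Instances.} Let $n$ be a multiple of $d$, and let $\bT$ apply $T$ to each block of $\R^n$. An \emph{instance of order $n$ and gap $\gamma$} is a map
\[
S(p)=a+U\bT(p),\qquad \|U\|\le1-\gamma\ .
\]
Given a point $x$ and $\gamma'>\gamma$, the anchored map $S'=\gamma'x+(1-\gamma')S$ is an instance with the larger gap $\gamma'$.

{\bf Frames.} For $z=(p,q)$ and $\tilde z=(\tilde p,\tilde q)$ in $\R^n\times\R^n$, put
\[
[z,\tilde z]=\ip{p}{\tilde p}-\ip{q}{\tilde q},\qquad [z]=[z,z]\ .
\]
A \emph{frame} is a $2n\times2n$ matrix $\Lambda$ that preserves this form. We write $\Lambda_{11},\Lambda_{12},\Lambda_{21},\Lambda_{22}$ for its blocks. Let $\iota u=(u,u)$, and call the range of $\iota$ the \emph{diagonal}. The form vanishes on the diagonal. Hence, if $z_1+z_2$ and $\tilde z_1+\tilde z_2$ are both diagonal, then
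\begin{equation}\label{eq:polar}
[z_1,\tilde z_1]+[z_2,\tilde z_2]=2\Big[\frac{z_1-z_2}2,\frac{\tilde z_1-\tilde z_2}2\Big]\ .
\end{equation}
The graph $\G=\{(p,S'(p))\}$ satisfies $[z-\tilde z]\ge\gamma'\|p-\tilde p\|^2$. We work with its symmetrization
\[
\G^s=\{(z_1-z_2)/2:\ z_1,z_2\in\G,\ z_1+z_2\text{ diagonal}\}\ .
\]
Clearly $\G^s=-\G^s$, and $0\in\G^s$ because $S'$ has a fixed point. Applying \eqref{eq:polar} to the differences of two pairs, and using convexity of $\|\cdot\|^2$, gives
\begin{equation}\label{eq:mono}
[z-\tilde z]\ge\gamma'\|p-\tilde p\|^2\qquad\text{for all }z,\tilde z\in\G^s\ .
\end{equation}

{\bf Probes.} Given a frame $\Lambda$, set $V=-\Lambda_{11}^{-1}\Lambda_{12}$ and
\[
B=\begin{pmatrix}\Lambda_{11}^{-1}\\-\Lambda_{11}^{-1}\end{pmatrix},\qquad
W=\frac12\begin{pmatrix}I+V&I-V\\I-V&I+V\end{pmatrix},\qquad
E_i=\frac12\begin{pmatrix}\Lambda_{2i}&-\Lambda_{2i}\end{pmatrix}.
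\]
For $\xi\in\R^n$, a \emph{probe} is the fixed point of
\[
S_{\Lambda,\xi}(p_1,p_2)=B\xi+W\begin{pmatrix}S'(p_1)\\S'(p_2)\end{pmatrix}.
\]
The next proposition shows that a probe is as well conditioned as $S'$, however distorted the frame is.

\begin{prop}\label{prop:probe}
These matrices are well defined, $\|B\|\le\sqrt2$, and $S_{\Lambda,\xi}$ is an instance of order $2n$ and gap $\gamma'$. The set $\Lambda\G^s$ is the graph of a continuously differentiable nonexpansive map $O_\Lambda:\R^n\to\R^n$. If $(p_1,p_2)$ is the probe for $\xi$, then
\begin{equation}\label{eq:jac}
DO_\Lambda(\xi)=(E_1+E_2G)(I-WG)^{-1}B,\qquad G=\mathrm{diag}(DS'(p_1),DS'(p_2))\ .
\end{equation}
\end{prop}
\begin{proof}
From $[\Lambda(p,0)]=\|p\|^2$ we get $\|\Lambda_{11}p\|\ge\|p\|$, so $\|\Lambda_{11}^{-1}\|\le1$. The first block of $\Lambda(Vq,q)$ is zero, so $[(Vq,q)]\le0$ and $\|V\|\le1$. The matrix $W$ is orthogonally similar to $\mathrm{diag}(I,V)$, so $\|W\|\le1$. Thus $S_{\Lambda,\xi}$ is an instance with gap $\gamma'$.

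Let $z_i=(p_i,q_i)\in\G$. The sum $z_1+z_2$ is diagonal and the first block of $\Lambda(z_1-z_2)/2$ equals $\xi$ if and only if
\[
p_1+p_2=q_1+q_2,\qquad p_1-p_2=2\Lambda_{11}^{-1}\xi+V(q_1-q_2)\ .
\]
This is the fixed point equation of $S_{\Lambda,\xi}$, which has exactly one solution. So $\Lambda\G^s$ is a graph, and $O_\Lambda(\xi)=E_1(p_1,p_2)+E_2(q_1,q_2)$. The map is nonexpansive by \eqref{eq:mono}. The implicit function theorem gives differentiability and \eqref{eq:jac}.
\end{proof}

For a matrix $D$ with $\|D\|\le1$ and $\tau\in(0,1]$, define
\[
X(D)=\begin{pmatrix}0&D^\top\\D&0\end{pmatrix},\qquad
\Gamma(D,\tau)=\big(I+(1-\tau)X(D)\big)^{-1}\big(I-(1-\tau)X(D)\big)\ .
\]

{\bf Parameters.} The method has a depth $k\ge2$, a ratio $\kappa\ge4$ that is a power of $4$, and a confidence parameter $Z\ge1$. Level $j$ handles the gap $\gamma_j=\kappa^{-j}/4$. At level $j\ge1$, for an instance of order $n$ and a current error bound $r$, we write $\gamma=\gamma_j$, $\gamma'=\gamma_{j-1}$, and
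\begin{gather*}
\rho=\sqrt{\gamma'}\,r,\qquad J=\lceil\log_{4/3}k\rceil,\qquad \Theta=25Zn^2,\qquad R_i=\Theta^4(9/\gamma')^{(3/4)^i},\qquad R=36\,\Theta^4\kappa,\\
\lambda=\frac1{128\kappa},\qquad \ell=\frac{\lambda\rho}{4nR},\qquad \zeta=\frac{\gamma r^2}{20\ell},\qquad t_*=\Big\lceil\frac{72R^2\rho^2}{\ell^2}\Big\rceil .
\end{gather*}
We also choose dyadic numbers $\tau_i\in[R_i^{-1/4}/2,\,R_i^{-1/4}]$. Note that $\Theta R_i^{3/4}=R_{i+1}$. Since $9/\gamma'\le(36\kappa)^k$, we also have $R_J\le R$.

\begin{algorithm}[ht]
\caption{$\Solve(j,S,\nu)$}\label{alg}
\KwIn{An instance $S$ with gap $\gamma_j$ whose fixed point $x^*$ satisfies $\|x^*\|\le2^\nu$.}
\KwOut{A point within $2^{-\nu}$ of $x^*$.}
\lIf{$j=0$}{apply $S$ to the origin $O(\nu)$ times and return the result}
$x\leftarrow0$, $r\leftarrow2^\nu$\;
\While{$r>2^{-\nu}$}{
 $S'\leftarrow\gamma'x+(1-\gamma')S$, $\ \Lambda\leftarrow I$\;
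 \For{$i=0,\dots,J-1$}{
  draw $\xi$ uniformly from $[-\rho,\rho]^n$ and compute its probe by $\Solve(j-1,S_{\Lambda,\xi},\cdot)$\;
  from the probe, define $\widehat D$ with $\|\widehat D\|\le1$ and $\|\widehat D-DO_\Lambda(\xi)\|\le1/R_i$\;\label{line:D}
  $\Lambda\leftarrow\Gamma(\widehat D,\tau_i)\Lambda$\;
 }
 $M\leftarrow\iota^\top\Lambda^\top\Lambda\iota$\;
 by $\Solve(j-1,S',\cdot)$, find $p^0$ within $M$-distance $\rho$ of the fixed point of $S'$\;\label{line:p0}
 \For{$t=0,\dots,t_*-1$}{
  $F_t\leftarrow p^t-S(p^t)$, and choose $\omega_t$ with $\frac12\le\omega_t(\|F_t\|_{M^{-1}}+\zeta)\le1$\;
  $p^{t+1}\leftarrow p^t-\frac\ell2\,\omega_tM^{-1}F_t$\;
 }
 $x\leftarrow\sum_{t<t_*}\omega_tp^t/\sum_{t<t_*}\omega_t$, $\ r\leftarrow r/2$\;
}
\Return $x$\;
\end{algorithm}

Algorithm~\ref{alg} gives the method. We call one pass through its outer loop an \emph{epoch}. An epoch makes $J+1$ recursive calls, followed by many steps that involve no recursion. The matrices $U$, $\widehat D$, $\Lambda$ and $M$ are never stored. Section~\ref{sec:memory} explains how they are applied and fixes the accuracy of the recursive calls.

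\section{Subpolynomial rate in nearly linear memory}\label{sec:rate}
We now state the main results. In all of them, $C$ is an absolute constant and $k$ is any integer with $2\le k\le L$.

\begin{thm}[Anchored equation]\label{thm:anchor}
Suppose Assumption~\ref{ass} holds and $\|a\|,\|T(0)\|\le3$. Let $\gamma\le1/2$ be a power of two, $\epsilon\in(0,1)$, and $L=\max\{100,\lceil\log_2(dH/(\gamma\epsilon))\rceil\}$. There is a randomized algorithm that, with probability at least $1-L^{-2}$, returns a point within $\epsilon$ of $x_\gamma(a)$. It uses
\[
L^{O(k)}\,d^{C}\,\gamma^{-1/k}\ \text{ evaluations}\qquad\text{and}\qquad k^{O(k)}\,d\,L^{C}\ \text{ bits of memory}.
\]
\end{thm}

\begin{thm}[Fixed point residual]\label{thm:res}
Suppose Assumption~\ref{ass} holds and $T$ has a fixed point in the unit ball. Let $\epsilon\in(0,1)$ and $L=2+\log_2(dH/\epsilon)$. With probability at least $0.99$, one can find $x$ with $\|x-T(x)\|\le\epsilon$ using $L^{O(k)}d^C\epsilon^{-1/k}$ evaluations and $k^{O(k)}dL^C$ bits.
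\end{thm}

\begin{thm}[Linear convergence under sharpness]\label{thm:sharp}
Suppose in addition that $\alpha\,\dist(x,\Fix T)\le\|x-T(x)\|$ whenever $\|x\|\le3$, for a known $\alpha\in(0,1]$. Let $L=2+\log_2(dH/(\alpha\epsilon))$. With probability at least $0.99$, one can find $x$ with $\dist(x,\Fix T)\le\epsilon$ using $L^{O(k)}d^C\alpha^{-1/k}$ evaluations and $k^{O(k)}dL^C$ bits.
\end{thm}

\begin{rem}
A constant $k\ge1/\delta$ gives the bounds in the abstract. If $\epsilon=d^{-s}$ and $H\le d^s$ for a fixed $s\ge2$, then $k=\lceil s\rceil$ gives $\widetilde O(d^{C+1})$ evaluations and $\widetilde O(d)$ bits. In comparison, the bound for Halpern iteration is $d^s$ evaluations.
\end{rem}
\begin{rem}
Taking $k$ of order $\sqrt{L/\log L}$ gives
\[
d^C\,e^{O(\sqrt{L\log L})}\ \text{ evaluations}\qquad\text{and}\qquad d\,e^{O(\sqrt{L\log L})}\ \text{ bits}.
\]
So $d^{C+o(1)}$ evaluations and $d^{1+o(1)}$ bits suffice whenever $L=o(\log^2d/\log\log d)$. Some power of $d$ is unavoidable, by the high-dimensional lower bounds \cite{AHLL,PR}.
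\end{rem}

Theorem~\ref{thm:anchor} is proved in Sections~\ref{sec:epoch} and~\ref{sec:memory}. Here we deduce the other two theorems, starting from a standard fact.

\begin{lem}\label{lem:anchor}
If $x^*\in\Fix T$ and $x=x_\gamma(a)$, then $\|x-x^*\|\le\|a-x^*\|$ and $\|x-T(x)\|\le2\gamma\|a-x^*\|$.
\end{lem}
\begin{proof}
We have $a-x=\frac{1-\gamma}\gamma(x-T(x))$, and $\ip{x-T(x)}{x-x^*}\ge0$ by nonexpansiveness. Therefore $\|x-x^*\|^2+\|a-x\|^2\le\|a-x^*\|^2$, which gives both claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Apply Theorem~\ref{thm:anchor} with $a=0$, $\gamma\in(\epsilon/8,\epsilon/4]$ and accuracy $\epsilon/4$. The residual at $x_\gamma(0)$ is at most $\epsilon/2$ by Lemma~\ref{lem:anchor}, and the residual is $2$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $\gamma\in(\alpha/16,\alpha/8]$ and $a^0=0$. Let $a^{t+1}$ approximate $x_\gamma(a^t)$ within $\epsilon/4$, for $\lceil\log_2(2/\epsilon)\rceil$ rounds. These errors sum to at most $1$, so Lemma~\ref{lem:anchor} keeps all the points in the ball of radius $3$. The same lemma and sharpness give
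\[
\dist(a^{t+1},\Fix T)\le\tfrac14\dist(a^t,\Fix T)+\tfrac\epsilon4\ .
\]
The final distance is at most $\epsilon/2+\epsilon/3$. The number of rounds is at most the parameter $L\ge100$ of Theorem~\ref{thm:anchor}, so all rounds succeed with probability at least $0.99$.
\end{proof}

\section{Two-stage analysis of an epoch}\label{sec:epoch}
In this section we show that an epoch halves the error. In the first stage, the probes produce a frame in which a certain level set is small. In the second stage, that frame rounds a convex set containing the solution, so that a preconditioned subgradient method is fast.

\begin{thm}\label{thm:epoch}
Suppose an epoch starts with $\|x-x^*\|\le r$, and lines~\ref{line:D} and~\ref{line:p0} meet their specifications. Each of the $J$ draws of $\xi$ fails with conditional probability at most $1/Z$, and if none fails, the epoch ends with $\|x-x^*\|\le r/2$. This remains true if every $p^{t+1}$ is computed with an error of $M$-norm at most $\ell/(40t_*)$, and the final average with an error of norm at most $r/20$.
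\end{thm}

Failure of a draw is defined in Lemma~\ref{lem:read}. Throughout this section, $x_0$ is the anchor of the epoch and $x'$ is the fixed point of $S'$.

\subsection{Stage I: rounding by probes}
Define the closed set
\[
\K=\big\{v\in\R^{2n}:\ [v]\ge-\rho^2,\quad 2[v,z]\le\rho^2+[z]\ \text{ for all }z\in\G^s\big\},
\]
which contains $0$, and let $\rad(\Lambda)=\sup_{v\in\K}\|\Lambda v\|/\rho$. The second condition describes a level set of the Fitzpatrick function of $\G^s$. By scaling, we may take $\rho=1$ in the proofs of this subsection.

\begin{lem}\label{lem:start}
It holds that $\rad(I)\le9/\gamma'\le R_0$.
\end{lem}
\begin{proof}
Let $v=(p,q)\in\K$, so that $\|q\|\le\|p\|+1$. We may assume $p\ne0$. Put $e=p/\|p\|$ and $z=(e,O_I(e))\in\G^s$. Then $[z]\le1$, and \eqref{eq:mono} gives $\|O_I(e)\|\le1-\gamma'/2$. Hence
\[
2\ge2[v,z]\ge2\|p\|-(2-\gamma')(\|p\|+1)\ge\gamma'\|p\|-2\ .
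\]
Thus $\|p\|\le4/\gamma'$ and $\|v\|\le2\|p\|+1\le9/\gamma'$.
\end{proof}

The next lemma is the key step. It says that one random Jacobian nearly reproduces all the long vectors of $\K$ at once.

\begin{lem}\label{lem:read}
Suppose $\rad(\Lambda)\le R_i$. Let $\xi$ be uniform on $[-\rho,\rho]^n$ and let $D=DO_\Lambda(\xi)$. With probability at least $1-1/Z$,
\begin{equation}\label{eq:good}
\sup_{v\in\K}\|(I-X(D))\Lambda v\|\le5Zn^2\sqrt{R_i}\,\rho\ .
\end{equation}
We say that the draw \emph{fails} if \eqref{eq:good} is false.
\end{lem}
\begin{proof}
Fix $v\in\K$, write $\Lambda v=(p,q)$, and define
\[
\varphi(\xi)=[\Lambda v,(\xi,O_\Lambda(\xi))]=\ip p\xi-\ip q{O_\Lambda(\xi)}\ .
\]
Both $(\xi,O_\Lambda(\xi))$ and its negative lie in $\Lambda\G^s$. So the definition of $\K$ gives the two-sided bound $|\varphi(\xi)|\le(1+\|\xi\|^2)/2\le n$ on the cube. Integrating along one coordinate, each partial derivative of $\varphi$ has expectation at most $n$ in absolute value. Hence
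\[
\mathbb E\ip p{\nabla\varphi(\xi)}\le n\|p\|_1\le n^{3/2}R_i\ .
\]
Since $\nabla\varphi(\xi)=p-D^\top q$, we have
\begin{align*}
\|(I-X(D))\Lambda v\|^2&=\|p-D^\top q\|^2+\|q-Dp\|^2\le2\big(\|p\|^2+\|q\|^2-2\ip q{Dp}\big)\\
&=4\ip p{\nabla\varphi(\xi)}-2[v]\le4\ip p{\nabla\varphi(\xi)}+2\ ,
\end{align*}
where the first inequality uses $\|D\|\le1$ and the second uses $[v]\ge-1$. The expectation of the left side is therefore at most $6n^2R_i$.

The set $\K$ is compact. Among the bases of its span that consist of elements of $\K$, choose one of maximal volume. It has at most $2n$ elements, and by Cramer's rule every $v\in\K$ has coefficients in $[-1,1]$ in this basis. So the supremum in \eqref{eq:good} has expectation at most $2n\sqrt{6n^2R_i}\le5n^2\sqrt{R_i}$. Markov's inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:cayley}
If $\|D\|\le1$ and $\tau\in(0,1]$, then $\Gamma=\Gamma(D,\tau)$ is a frame, $\|\Gamma\|\le2/\tau$, and for all $w$,
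\[
\|\Gamma w\|\le\tau\|w\|+\frac2\tau\|(I-X(D))w\|\ .
\]
\end{lem}
\begin{proof}
Let $\Sigma=\mathrm{diag}(I,-I)$. The matrix $X=X(D)$ is symmetric and $\Sigma X\Sigma=-X$. So $\Gamma$ is symmetric and $\Sigma\Gamma\Sigma=\Gamma^{-1}$, which gives $\Gamma^\top\Sigma\Gamma=\Sigma$.

An eigenvalue $s\in[-1,1]$ of $X$ corresponds to the eigenvalue $g=\frac{1-(1-\tau)s}{1+(1-\tau)s}\in(0,2/\tau]$ of $\Gamma$. If $s\ge0$, then $g\le\tau+(1-s)$. If $s<0$, then $g\le\frac2\tau(1-s)$. In both cases $g\le\tau+\frac2\tau(1-s)$, and the triangle inequality in the eigenbasis gives the claim.
\end{proof}

\begin{prop}\label{prop:round}
If no draw fails, the final frame satisfies $\rad(\Lambda)\le R$. Every frame of the epoch satisfies $\|\Lambda^{-1}\|=\|\Lambda\|\le9(4\Theta)^J/\gamma'$.
\end{prop}
\begin{proof}
We show by induction that the $i$-th frame has radius at most $R_i$. Lemma~\ref{lem:start} is the base case. By \eqref{eq:good} and line~\ref{line:D}, every $v\in\K$ satisfies $\|(I-X(\widehat D))\Lambda v\|\le6Zn^2\sqrt{R_i}$. Lemma~\ref{lem:cayley} then bounds the next radius by
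\[
\tau_iR_i+\frac{12Zn^2\sqrt{R_i}}{\tau_i}\le(1+24Zn^2)R_i^{3/4}\le R_{i+1}\ .
\]
Finally, $\Lambda^{-1}=\Sigma\Lambda^\top\Sigma$ and $\|\Lambda\|\le\prod_{i<J}4R_i^{1/4}\le9(4\Theta)^J/\gamma'$.
\end{proof}

\subsection{Stage II: preconditioned descent}
We now assume $\rad(\Lambda)\le R$, and recall that $\|u\|_M=\|\Lambda\iota u\|$. Consider
\[
K=\{w\in\R^n:\ \|S'(p)-w\|^2\le\|p-w\|^2+\rho^2\ \text{ for all }p\in\R^n\}\ .
\]
Each of these conditions is linear in $w$, so $K$ is closed and convex. The next proposition shows that the upper bound on $\K$ gives both an outer and an inner ball for $K$.

\begin{prop}\label{prop:K}
The following hold.
\begin{enumerate}
\item[(i)] $K$ contains $x'$ and $x^*$, and $\|w-x'\|\le\sqrt2\,r$ for all $w\in K$.
\item[(ii)] $\|w-\tilde w\|_M\le2R\rho$ for all $w,\tilde w\in K$.
\item[(iii)] There is a point $c$ such that $c+u\in K$ whenever $\|u\|_M\le\rho/(4nR)$.
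\end{enumerate}
\end{prop}
\begin{proof}
The point $x'$ is in $K$ because $S'$ is nonexpansive. By convexity of $\|\cdot\|^2$,
\[
\|S'(p)-x^*\|^2\le\gamma'\|x_0-x^*\|^2+(1-\gamma')\|S(p)-x^*\|^2\le\rho^2+\|p-x^*\|^2\ ,
\]
so $x^*\in K$. For the rest of the proof, translate $\R^n$ so that $x'=0$. This does not change $\G^s$ or $\K$. Now $0\in\G$ and $[z]\ge0$ on $\G$. Writing $g(p,q)=p-q$, we have
\begin{equation}\label{eq:K}
w\in K\iff2\ip w{g(z)}=2[\iota w,z]\le\rho^2+[z]\quad\text{for all }z\in\G\ .
\end{equation}

(i) For $w\in K$, take the point $z\in\G$ with $p=w/2$. Since $[z]\le2\ip p{g(z)}$, \eqref{eq:K} gives $2\ip p{g(z)}\le\rho^2$. Also $\ip p{g(z)}\ge\gamma'\|p\|^2$. Hence $\|w\|^2\le2\rho^2/\gamma'=2r^2$.

Both remaining parts use the following claim.

\emph{Claim.} Suppose $m_1+m_2$ is diagonal, $[m_1,m_2]\le\rho^2$, and $2[m_i,z]\le\rho^2+[z]$ for all $z\in\G$ and $i=1,2$. Then $v=(m_1-m_2)/2\in\K$.

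Indeed, $[v]=[(m_1+m_2)/2]-[m_1,m_2]\ge-\rho^2$. For $z=(z_1-z_2)/2\in\G^s$, two uses of \eqref{eq:polar} give
\[
2[v,z]=[m_1,z_1]+[m_2,z_2]\le\rho^2+\tfrac12([z_1]+[z_2])=\rho^2+[z]\ .
\]

(ii) Apply the claim with $m_1=\iota w$ and $m_2=\iota\tilde w$.

(iii) We first show that every $u\notin K-K$ has $\|u\|_M>\rho/(2R)$. For such $u$, the system
\[
2\ip w{g(z)}\le\rho^2+[z],\qquad2\ip{w+u}{g(z)}\le\rho^2+[z]\qquad(z\in\G)
\]
has no solution $w$. The map $p\mapsto p-S'(p)$ is onto, so $2n$ of these inequalities confine $w$ to a box. By compactness, a finite subsystem has no solution. Farkas' lemma gives finitely supported nonnegative measures $\mu_1,\mu_2$ on $\G$ such that, with $m_i=\int z\,d\mu_i$,
\[
g(m_1)+g(m_2)=0,\qquad\int(\rho^2+[z])\,d(\mu_1+\mu_2)<2\ip u{g(m_2)}\ .
\]
Scale the measures so that the integral equals $\rho^2$. Then each has mass at most $1$, and the numbers $e_i=\int[z]\,d\mu_i\ge0$ satisfy $e_1+e_2\le\rho^2$. Add mass at $0\in\G$ to make both of them probability measures. This changes neither $m_i$ nor $e_i$. Integrating the inequality $[z-\tilde z]\ge0$ gives
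\[
2[m_i,z]\le e_i+[z]\quad(z\in\G),\qquad2[m_1,m_2]\le e_1+e_2\ .
\]
By the claim, $v=(m_1-m_2)/2\in\K$. Since $g(v)=-g(m_2)$,
\[
\rho^2<-2[\iota u,v]=-2[\Lambda\iota u,\Lambda v]\le2\|u\|_M\,R\rho\ ,
\]
as required.

Now take $M$-orthogonal vectors $u_1,\dots,u_n$ of $M$-norm $\rho/(2R)$. There are points $w_i$ with $w_i,\,w_i+u_i\in K$. Put $c=\frac1n\sum_i(w_i+u_i/2)$. By convexity, $c+\frac1n\sum_is_iu_i\in K$ whenever all $|s_i|\le1/2$. These points cover the ball in (iii).
\end{proof}

The set $K$ was defined by $S'$. The next lemma turns its inner ball into an inequality for the original map $S$, at the cost of a factor of order $\kappa$.

\begin{lem}\label{lem:cut}
Let $F(p)=p-S(p)$ and $y=(1-\lambda)x^*+\lambda c$. For every $p\in\R^n$,
\[
\ip{F(p)}{p-y}\ge\ell\,(\|F(p)\|_{M^{-1}}+\zeta)+\gamma\big(0.9\|p-x^*\|^2-0.15r^2\big)\ .
\]
\end{lem}
\begin{proof}
Put $s=\|p-x^*\|$ and let $w\in K$. The definition of $K$ gives $\ip{p-S'(p)}{w-p}\le\rho^2/2$. Moreover, $p-S'(p)=(1-\gamma')F(p)+\gamma'(p-x_0)$. Therefore
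\[
\ip{F(p)}{w-p}\le\tfrac43\gamma'\big(\tfrac12r^2+(s+r)(s+3r)\big)\le\gamma'(3s^2+10r^2)\ ,
\]
where the first inequality uses $\gamma'\le1/4$ and $\|w-x^*\|\le3r$, which follows from Proposition~\ref{prop:K}(i). Since $S$ has gap $\gamma$, we also have $\ip{F(p)}{x^*-p}\le-\gamma s^2$. Combine the two bounds with weights $\lambda$ and $1-\lambda$, and use $\lambda\gamma'=\gamma/128$:
\[
\ip{F(p)}{(1-\lambda)x^*+\lambda w-p}\le-\gamma(0.9s^2-0.1r^2)\ .
\]
Maximizing over $w$ in the ball of Proposition~\ref{prop:K}(iii) turns the left side into $\ip{F(p)}{y-p}+\ell\|F(p)\|_{M^{-1}}$. The claim follows from $\ell\zeta=0.05\gamma r^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:epoch}]
Lemma~\ref{lem:read} bounds the failure probabilities. Suppose no draw fails, so that $\rad(\Lambda)\le R$ by Proposition~\ref{prop:round}. Since $y\in K$, Proposition~\ref{prop:K}(ii) gives $\|p^0-y\|_M\le3R\rho$. Put $s_t=\|p^t-x^*\|$. An exact step satisfies
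\begin{align*}
\|p^{t+1}-y\|_M^2&=\|p^t-y\|_M^2-\ell\omega_t\ip{F_t}{p^t-y}+\tfrac{\ell^2}4\omega_t^2\|F_t\|_{M^{-1}}^2\\
&\le\|p^t-y\|_M^2-\tfrac{\ell^2}4-\ell\gamma\omega_t(0.9s_t^2-0.15r^2)\ ,
\end{align*}
where the inequality uses Lemma~\ref{lem:cut} and the choice of $\omega_t$.

Each step, exact or not, has $M$-length at most $\ell$. So all points stay within $M$-distance $3R\rho+t_*\ell\le2t_*\ell$ of $y$, and an error of size $\ell/(40t_*)$ adds at most $\ell^2/8$ to the bound above. Summing over $t$,
\[
\ell\gamma\sum_{t<t_*}\omega_t(0.9s_t^2-0.15r^2)\le9R^2\rho^2-t_*\ell^2/8\le0\ .
\]
By convexity, the weighted average is within $r/\sqrt6$ of $x^*$. Finally, $1/\sqrt6+1/20<1/2$.
\end{proof}

\section{Implementation in nearly linear memory}\label{sec:memory}
It remains to run Algorithm~\ref{alg} without storing a matrix. We keep only the probes, together with formulas that express each matrix through the Jacobians at the probes.

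An \emph{expression} is a formula built from leaves by sums, products, transposes and inverses. Its \emph{size} is its number of nodes. A \emph{leaf} is either a $0/1$ matrix that selects or places a block, a dyadic multiple of the identity, or a finite-difference Jacobian of $\bT$ at a stored point with step $2^{-\beta/2}$. An entry of a leaf has $O(\beta)$ bits and can be recomputed with two evaluations. Since the oracle is deterministic, an expression denotes one fixed rational matrix.

\begin{lem}\label{lem:linalg}
Let $E$ be a well-defined expression of size $m$ whose matrices have at most $N\ge d$ rows and columns, and suppose $\log(mN)\le\beta$. For a stored vector $w$, the product $Ew$ can be computed and rounded to the working precision with $O((mN)^6\beta)$ evaluations and $O(mN\beta)$ bits, in polynomial time.
\end{lem}
\begin{proof}
Push all transposes to the leaves. We attach to each subexpression $E'$ a linear system in an input $w$, an output $y$ and auxiliary unknowns $t$. It has as many equations as $(y,t)$ has coordinates. For every $w$ it has exactly one solution, and in that solution $y=E'w$.

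For a leaf, the system is $y=E'w$. For a sum, give both systems the same input and add their outputs. For a product, feed one output into the other input. For an inverse, exchange the roles of $w$ and $y$. In the end, $Ew$ is part of the solution of a nonsingular system of order $N'=O(mN)$. After scaling, its entries are integers of $O(\beta)$ bits, each available with $O(1)$ evaluations.

By Cramer's rule, each coordinate of $Ew$ is a ratio of two determinants, and each determinant has $O(N'\beta)$ bits. We compute a determinant modulo each of the first $O(N'\beta)$ primes larger than $N'$, and accumulate it by Chinese remaindering. Modulo such a prime, Newton's identities give the determinant from the traces of the first $N'$ powers. Those traces are found by multiplying each unit vector by the matrix $N'$ times, which takes $O(N'^4)$ entry requests and $O(N')$ stored residues. We treat one coordinate at a time, and discard its determinant after dividing and rounding.
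\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anchor}]
We prove the bounds with $\gamma^{-6/k}$ in place of $\gamma^{-1/k}$. Replacing $k$ by $6k$ and $L$ by $6L$ then gives the theorem. We may also assume that $L$ exceeds a large absolute constant. Set
\[
\kappa=4^{\lceil\log_4(1/\gamma)/k\rceil}\le4\gamma^{-1/k},\qquad Z=L^{7k}\ .
\]
Then $\gamma_k\le\gamma$, so the right side of \eqref{eq:anchored} is an instance of order $d$ and gap $\gamma_k$. Its fixed point has norm at most $6/\gamma$. We call $\Solve$ on it at level $k$ with $\nu=L+3$. The algorithm aborts if a number overflows or a system is singular; neither happens when no draw fails.

\emph{Magnitudes.} Every instance has order $n\le2^kd$, and $\log(1/\gamma_k)=O(L)$. Also $\log\Theta=O(L\log L)$ and $J=O(\log L)$. By Proposition~\ref{prop:round}, the quantities $n$, $H$, $1/\gamma_k$, $R_i$, $R$, $t_*$, $\|\Lambda\|$, $\|M\|$ and $\|M^{-1}\|$ are all at most $2^{O(L^2)}$.

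\emph{Accuracy of the Jacobians.} Let $\widehat p$ approximate the probe $p=(p_1,p_2)$. Define $\widetilde G$ and $\widetilde D$ by \eqref{eq:jac}, with finite differences at $\widehat p$ in place of $D\bT$. By Assumption~\ref{ass},
\[
e:=\|\widetilde G-G\|\le H\|\widehat p-p\|+3\sqrt d\,H\,2^{-\beta/2}\ .
\]
If $e\le\gamma'/2$, then $I-WG$ and $I-W\widetilde G$ have inverses of norm at most $1/\gamma'$ and $2/\gamma'$. Since $\|E_i\|\le\|\Lambda\|/\sqrt2$ and $\|B\|\le\sqrt2$, it follows that
\[
\|\widetilde D-DO_\Lambda(\xi)\|\le6\|\Lambda\|\,e/\gamma'^2\ .
\]
Choose a dyadic $\sigma\in[1/(4R_i),1/(2R_i)]$ and put $\widehat D=(1-\sigma)\widetilde D$. If the last error is at most $\sigma$, then $\|\widehat D\|\le1$ and $\|\widehat D-DO_\Lambda(\xi)\|\le2\sigma\le1/R_i$. So line~\ref{line:D} is met once the probe has accuracy $2^{-O(L^2)}$ and $\beta$ is a large enough multiple of $L^2$. The matrix $\Lambda$ is \emph{exactly} a frame, because Lemma~\ref{lem:cayley} applies to $\widehat D$ itself. In particular, the gaps of the recursive instances are exact.

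\emph{Working precision.} Consider a call with parameter $\nu$. The fixed points of its recursive instances have norm at most $2^{\nu+O(L)}$, and line~\ref{line:p0} needs accuracy $2^{-\nu-O(L^2)}$. We truncate $\xi$ and round the constant term of each recursive instance to the working precision. This moves its fixed point by $O(\sqrt n\,2^{-\beta}/\gamma')$. Hence it suffices to give the recursive calls the parameter $\nu+O(L^2)$, and every call has $\nu=O(L^3)$.

In the descent, all vectors and weights have size at most $2^{O(L^3)}$. The numbers $\ell$, $\zeta$, $\omega_t$ and the tolerances of Theorem~\ref{thm:epoch} are at least $2^{-O(L^3)}$. So $\beta=O(L^3)$ bits meet all the tolerances. They also suffice at level $0$, where $S$ contracts by the factor $3/4$.

\emph{Correctness.} A call has $2\nu\le L^4$ epochs, and each epoch makes $J+1\le L$ recursive calls. So there are at most $2L^{5k}$ calls and at most as many draws. By a union bound, some draw fails with probability at most $2L^{5k}/Z\le L^{-2}$. Otherwise every call is correct, by Theorem~\ref{thm:epoch} and induction on the level.

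\emph{Cost.} By \eqref{eq:jac} and the definition of $\Gamma$, one update of the frame uses a constant number of copies of $\Lambda$ and $U$. After $J=O(\log k)$ updates, the expressions for $\Lambda$, for $M^{-1}$ and for the matrix of a recursive instance are at most $k^{O(1)}$ times as large as that for $U$. Over $k$ levels, every expression has size $k^{O(k)}$.

At any moment at most $k+1$ calls are active. Each stores $O(J+1)$ vectors of length $O(2^kd)$, together with its expressions. With Lemma~\ref{lem:linalg}, the memory is $k^{O(k)}d\,L^{O(1)}$ bits.

An epoch has $t_*=O(n^2R^4\kappa^2)=L^{O(k)}d^{34}\kappa^6$ descent steps. Each step, and each recursive call, needs $O(1)$ evaluations of $\bT$ and $O(1)$ uses of Lemma~\ref{lem:linalg}. The total number of evaluations is therefore $L^{O(k)}d^{40}\gamma^{-6/k}$.
\end{proof}

\section{Extensions: convex minimization, saddle points and LP}\label{sec:ext}
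In this section we apply the theorems to standard problem classes. Each statement holds with probability at least $0.99$, uses $k^{O(k)}dL^{O(1)}$ bits outside the oracle, and allows any integer $2\le k\le L$.

\begin{cor}[Smooth convex and monotone problems]\label{cor:smooth}
Let $F:\R^d\to\R^d$ be monotone and $1$-Lipschitz, with an $H$-Lipschitz Jacobian and a zero in the unit ball. Let $L=2+\log_2(dH/\epsilon)$. Then $L^{O(k)}d^C\epsilon^{-1/k}$ evaluations of $F$ suffice to find $x$ with $\|F(x)\|\le\epsilon$. If $F=\nabla f$, we also obtain $f(x)-\min f\le2\epsilon$.
\end{cor}
\begin{proof}
The resolvent $T=(I+F/2)^{-1}$ is nonexpansive, and $DT=(I+DF(T(\cdot))/2)^{-1}$ is $H$-Lipschitz. It is evaluated by $O(\beta)$ steps of the contraction $y\mapsto x-F(y)/2$. We have $F(T(x))=2(x-T(x))$, so we apply Theorem~\ref{thm:res} with accuracy $\epsilon/3$ and return $T(x)$. By Lemma~\ref{lem:anchor}, this point is within distance $2$ of the given zero. Convexity then gives the bound on $f$.
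\end{proof}
The choice $F=(\nabla_x\mathcal L,-\nabla_y\mathcal L)$ covers smooth convex-concave saddle functions $\mathcal L$.

We next return to PDHG for $\min\{c^\top x:Ax=b,\ x\ge0\}$, with $d$ primal and dual variables in total and step size $\eta\le1/(2\|A\|)$. Its operator $T$ is nonexpansive in the norm of $P=\left(\begin{smallmatrix}I/\eta&-A^\top\\-A&I/\eta\end{smallmatrix}\right)$. It is also sharp on bounded sets when the LP has an optimal solution \cite[Section~3]{LY}.

\begin{cor}[PDHG]\label{cor:pdhg}
Suppose an optimal primal-dual solution has $P$-norm at most $\varrho$, and $T$ is $\alpha$-sharp on the $P$-ball of radius $3\varrho$, where $\alpha\le1$. Let $L=2+\log_2(d/(\alpha\epsilon))$. Then $L^{O(k)}d^C\alpha^{-1/k}$ products with $A$ and $A^\top$ suffice to come within $P$-distance $\epsilon\varrho$ of the optimal set.
\end{cor}
\begin{proof}
Replace the projection $\max\{t,0\}$ by $\pi_h(t)=\frac12(t+\sqrt{t^2+4h^2})$, with $h=\varrho\sqrt\eta\,h_0$. This is the proximal map of $-h^2\log t$. So the new operator $T_h$ is again a PDHG operator for a convex problem, and it is nonexpansive in the $P$-norm. Also $0\le\pi_h(t)-\max\{t,0\}\le h$ and $0\le\pi_h''\le1/(4h)$.

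Use the coordinates $P^{1/2}z/\varrho$. Since $\|\eta P-I\|\le1/2$, the binomial series converts between coordinates with $O(\beta)$ products. In these coordinates, $T_h$ satisfies Assumption~\ref{ass} with $H=O(1/h_0)$ and is within $O(\sqrt d\,h_0)$ of $T$. Hence the solutions of \eqref{eq:anchored} for $T$ and $T_h$ differ by $O(\sqrt d\,h_0/\gamma)$. If $h_0$ is a small multiple of $\alpha\epsilon/\sqrt d$, this is at most $\epsilon/8$. Now follow the proof of Theorem~\ref{thm:sharp}, solving each anchored equation for $T_h$ to accuracy $\epsilon/8$.
\end{proof}

Corollary~\ref{cor:pdhg} shows what is possible in the operator model of \cite{LY}. It is not the best method for an explicit LP, where one can read the entries and combine an interior-point method with a linear-space solver \cite{LNY}. That route is not available when the constraints are too many to list, as in our last result.

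\begin{cor}[LP with exponentially many constraints]
Let $f(x)=\max_{i\le m}(\ip{a_i}x-b_i)$, with $\|a_i\|\le1$, have a minimizer $x^*$ in the unit ball. For $\epsilon\le1/2$, put $\mu=\epsilon/(1+\ln m)$ and $L=2+\log_2(d/\mu)$. Suppose we can evaluate the gradient of
\[
f_\mu(x)=\mu\ln\sum_i\exp\big((\ip{a_i}x-b_i)/\mu\big)\ .
\]
Then $L^{O(k)}d^C(\epsilon\mu)^{-1/k}$ evaluations suffice to find $x$ with $f(x)\le f(x^*)+3\epsilon$.
\end{cor}
\begin{proof}
The matrix $\mu\nabla^2f_\mu$ is a covariance of the vectors $a_i$, and $\mu^2\nabla^3f_\mu$ is their third central moment. So $T=I-\mu\nabla f_\mu$ satisfies Assumption~\ref{ass} with $H=8/\mu$, and $\|T(0)\|\le1$. Take $\gamma\in(\epsilon\mu/2,\epsilon\mu]$. The point $x_\gamma(0)$ minimizes $f_\mu(x)+\theta\|x\|^2/2$, where $\theta=\gamma/((1-\gamma)\mu)\le2\epsilon$. Since $f\le f_\mu\le f+\epsilon$, we get $f(x_\gamma(0))\le f(x^*)+2\epsilon$. Apply Theorem~\ref{thm:anchor}, and note that $f$ is $1$-Lipschitz.
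\end{proof}

\section{Conclusions}
For nonexpansive operators with a Lipschitz Jacobian, nearly linear memory is compatible with an arbitrarily small power of $1/\alpha$ or $1/\epsilon$, at the cost of one fixed polynomial in the dimension. The reason is that the operator can store its own preconditioner: a few well-chosen points determine it, and finding those points is a better conditioned problem than the original one. It remains open whether the dependence can be made polylogarithmic, and whether the smoothness assumption can be removed.

\end{document}
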